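# M-estimation without convexity: the exact high-dimensional limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times N$ Gaussian matrix with $n/N\to\delta$. We determine which empirical laws of the rows of $x\in\mathbb R^{N\times k}$ and of $Ax$ can occur together in the limit. This gives the limiting value, and a variational description of the global minimizers, of M-estimation with a general non-convex loss, a general non-convex separable penalty, a planted signal and any fixed number of indices. No replica symmetry or stability condition is assumed. The main new tool is that the free energy of a Gaussian process with a transitive symmetry group is concave in its covariance.

## 1. Introduction

### 1.1 Previous results

For convex losses and penalties, the error of an M-estimator in the proportional regime is described by a few scalar equations [1, 2, 3]. Bellec and Koriyama [4] recast these equations as an optimization over random variables and proved existence and uniqueness of their solution. Without convexity, the best results I know are the following.

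- Gordon's inequality still gives a one-sided bound. The scalar equations remain exact under stability conditions, or for large $\delta$ [5, 6]; see also [7]. Beyond this replica symmetric regime there are replica predictions [8].
- Parisi-type formulas were recently proved for perceptrons with a single weight vector, uniform on the sphere or on the cube [9, 10, 11].
- For other priors and non-convex losses, Camilli, Contucci, Gerace and Mingione [12] prove upper bounds on the free energy.
- Chen, Ho and Issa [13] treat general spin laws when the Hamiltonian is a Gaussian process, which an empirical risk is not.

As explained in [11], the perceptron formulas rest on a concavity property of the prior. It is known for centered Ising spins [14], spheres [15], and Ising spins of fixed magnetization [16]. It fails for general product priors. We prove that it holds in general once the empirical law of the coordinates is fixed, and use this to remove the convexity assumptions on both loss and penalty.

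### 1.2 The variational formula

Fix $k\ge1$ and let $n/N\to\delta\in(0,\infty)$. The matrix $A$ has iid $N(0,1/N)$ entries. The row labels $z_i$ and column labels $\theta_j$ are iid copies of Euclidean random vectors $Z$ and $\Theta$. All these are independent. We write $a\cdot b$ for the Euclidean or Frobenius product, $g$ for a standard Gaussian vector, and $\mu(u)=\int u\,d\mu$.

The **profile** of $x\in\mathbb R^{N\times k}$ is $(\nu_x,Q_x,\mu_x)$, where

- $\nu_x$ is the empirical law of the pairs $(x_j,\theta_j)$;
- $Q_x=x^\top x/N$;
- $\mu_x$ is the empirical law of the pairs $((Ax)_i,z_i)$.

Laws are compared in the bounded-Lipschitz metric. Let $\mathscr F_N(B)$ be the set of profiles of all $x$ with $|x|^2\le BN$.

A *chain* is a sequence of $k\times k$ matrices $0\preceq P_0\preceq\dots\preceq P_K$. Put $\Delta P_0=P_0$ and $\Delta P_j=P_j-P_{j-1}$. Given $0=m_0<\dots<m_K$ and a function $f_K=f$, define

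$$f_{j-1}(y,z)=\frac1{m_j}\log \mathbb E\, e^{m_jf_j(y+\Delta P_j^{1/2}g,\,z)},\qquad \mathcal E_{m,P}[f]=\mathbb E f_0(P_0^{1/2}g,Z).$$

For $\kappa\succeq0$, define the Moreau envelope $u^\kappa(y,z)=\sup_v\{u(y+\kappa^{1/2}v,z)-|v|^2/2\}$. It satisfies $(u^\kappa)^{\kappa'}=u^{\kappa+\kappa'}$.

A *tilt* is a sequence $G=(G_0,\dots,G_K)$ of random vectors in $\mathbb R^k$, with $G_0$ standard Gaussian and

$$\operatorname{cost}(G)=\sum_{j\ge1}\frac1{m_j}\,\mathbb E\operatorname{KL}\big(\operatorname{Law}(G_j\mid G_0,\dots,G_{j-1})\,\|\,N(0,I)\big)<\infty .$$

For a chain $q$ put $G^q=\sum_j\Delta q_j^{1/2}G_j$. For a square-integrable law $\varpi$ on $\mathbb R^k$, define

$$\mathcal W_\varpi(m,q)=\sup\big\{\mathbb E\,X\cdot G^q-\operatorname{cost}(G)\big\}-\frac12\sum_jm_j\,\mathbb E[XX^\top]\cdot\Delta q_j, \tag{1}$$

where the supremum is over joint laws of $X\sim\varpi$ and a tilt $G$.

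If $\nu$ is the law of $(X,\Theta)$, set $Q_\nu=\mathbb EXX^\top$ and $\mathcal W_\nu=\mathbb E\,\mathcal W_{\operatorname{Law}(X\mid\Theta)}$. A *scheme* for $\nu$ is a triple $(m,P,\kappa)$, of any length $K\ge0$, with $P_K=Q_\nu$. For $D\succeq0$, define

$$\mathcal S_\nu(m,P,\kappa)=\sup_{\text{chains }q}\Big\{\mathcal W_\nu(m,q)-\frac12\kappa\cdot q_K-\frac12\sum_{j<K}(m_{j+1}-m_j)(Q_\nu-P_j)\cdot q_j\Big\},$$

$$\boxed{\ \mathcal P(\nu,D;u)=\inf_{\text{schemes}}\big\{\delta\,\mathcal E_{m,P+D}[u^\kappa]+\mathcal S_\nu(m,P,\kappa)\big\}.\ }$$

Let $\mathcal M(\nu,D)$ be the set of laws $\mu$ with $\delta\mu(u)\le\mathcal P(\nu,D;u)$ for all bounded Lipschitz $u$. Finally, set

$$\mathscr F=\{(\nu,Q_\nu+D,\mu):\ D\succeq0,\ \mu\in\mathcal M(\nu,D)\},$$

where $\nu$ ranges over laws of $(X,\Theta)$ with $\mathbb E|X|^2<\infty$. The matrix $D$ records second moment carried by a vanishing fraction of the rows. Let $\mathscr F(B)$ be the part of $\mathscr F$ with $\operatorname{tr}(Q_\nu+D)\le B$.

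### 1.3 Results

**Theorem 1.** *For every $B>0$, $\mathscr F_N(B)\to\mathscr F(B)$ in Hausdorff distance, in probability. Each $\mathcal M(\nu,D)$ is compact and convex, and*

$$\max_{\mu\in\mathcal M(\nu,D)}\delta\mu(u)=\mathcal P(\nu,D;u) \tag{2}$$

*for every bounded Lipschitz $u$ and every continuous $u\le0$.*

Now suppose that $\Theta\in\mathbb R^k$ is square integrable, and let $\mathsf V\subseteq\mathbb R^k$ be a subspace. Consider

$$\mathcal L_N(b)=\frac1N\sum_{i\le n}\ell\big((A(b-\theta))_i,z_i\big)+\frac1N\sum_{j\le N}r(b_j),\qquad b\in\mathsf V^N.$$

Linear regression is the case $k=1$, $\mathsf V=\mathbb R$. If instead $\Theta\in\mathsf V^\perp$, then $(A(b-\theta))_i$ lists the projections of the $i$-th sample on the fitted and the true directions. This covers multi-index models, including the first layer of a network of fixed width.

Call a profile in $\mathscr F$ *admissible* if $X+\Theta\in\mathsf V$ almost surely and $\operatorname{range}D\subseteq\mathsf V$. We assume the following.

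- The loss satisfies $-C(1+|y|)\le\ell(y,z)\le C(1+|y|)^C+h(z)$ with $\mathbb E|h(Z)|<\infty$. It is continuous, or at least measurable and $\mu$-a.e. continuous for every admissible $\mu$.
- The penalty $r:\mathsf V\to[0,\infty]$ is lower semicontinuous and not identically infinite, and $r(b)/|b|^2\to\lambda\in[0,\infty]$ as $|b|\to\infty$.

This allows Tukey's loss, the $\ell_0$, $\ell_q$, SCAD and MCP penalties, and box or discrete constraints. With $\infty\cdot0=0$, define on admissible profiles

$$\mathcal L=\delta\mu(\ell)+\mathbb E_\nu\, r(X+\Theta)+\lambda\operatorname{tr}D .$$

**Theorem 2.** *Suppose that $\mathcal L_N(\hat b)\le\inf\mathcal L_N+o_P(1)$, and that $|\hat b|^2\le BN$ with high probability for some $B$. (The second condition is automatic if $\lambda>0$.) Then $\mathcal L$ attains its minimum. In probability, $\mathcal L_N(\hat b)\to\min\mathcal L$, and the distance from the profile of $\hat b-\theta$ to the set of minimizers tends to zero. If $\ell\ge0$ is continuous, then*

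$$\min\mathcal L=\min_{\text{admissible }\nu,D}\big\{\mathbb E_\nu\, r(X+\Theta)+\lambda\operatorname{tr}D-\mathcal P(\nu,D;-\ell)\big\}.$$

In particular, the error $|\hat b-\theta|^2/N$ converges to $\operatorname{tr}(Q_\nu+D)$ whenever all minimizers agree on this number. Without convexity they need not agree, and we do not claim uniqueness. The results concern global minimizers and say nothing about computing them.

Theorem 1 also identifies the laws attainable in projection pursuit [17], in every projection dimension $k$.

**Corollary 3.** *With trivial column labels, $\{\mu_x:Q_x=I\}$ converges in the same sense to the convex set $\mathcal M(N(0,I_k),0)$.*

**Relation to the convex theory.** Take $k=1$, put $\alpha^2=Q_\nu+D$, and keep only the schemes with $K=0$. By Kantorovich duality, the constraints on $(Y,Z)\sim\mu$ become

$$\|X\|_{L^2}\le\alpha,\qquad\|Y-\alpha G\|_{L^2}\le\mathbb E[XH]/\sqrt\delta,$$

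for some standard Gaussians $G$ independent of $Z$ and $H$ independent of $\Theta$. These are exactly the constraints in the program of Bellec and Koriyama. Their program is thus level zero of a hierarchy, and Theorem 1 says that the full hierarchy is exact.

The higher levels are needed. For $X$ uniform on $\{\pm1\}$ and $D=0$, level zero allows $Y=0$ when $\delta\le2/\pi$, while a union bound excludes it for every $\delta$.

The key new ingredient is the following.

**Theorem 4.** *Let a group act transitively on a finite set $T$. For $\xi\sim N(0,C)$ in $\mathbb R^T$, put $F(C)=\mathbb E\log\sum_te^{\xi_t}$. Then $F$ is concave on the cone of invariant covariance matrices.*

The proof of Theorem 4 uses Bochner's method for matrix weights, as in [18]. Fixing the empirical law is an idea also used in [13, 16]. Our upper bound follows Mourrat's contact-point method [19]; a scalar version is in [12]. The lower bound uses the Aizenman–Sims–Starr scheme [20], closed by concavity as in [11, 14].

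## 2. Proof of Theorem 4

By continuity we may assume $C\succ0$. Write $\xi=C^{1/2}g=\sum_ig_ib_i$ with $b_i\in\mathbb R^T$, and let $\pi_t\propto e^{\xi_t}$. Covariances below are taken under $\pi$, and a bar denotes centering under $\pi$. For functions of $g$ with values in $\mathbb R^T/\mathbb R\mathbf 1$, use the inner product $(f,h)=\mathbb E\operatorname{Cov}(f,h)$.

**Claim.** If $f$ is smooth, has finite norm, and is orthogonal to all constant functions, then $\|f\|\le\|\nabla f\|$.

For fixed vectors $f,h$ we have $\partial_i\pi(f)=\operatorname{Cov}(b_i,f)$ and $\partial_i\operatorname{Cov}(f,h)=\operatorname{Cov}(\bar b_i\bar f,h)$. So the adjoint of $\partial_i$ is $\partial_i^*f=g_if-\partial_if-\bar b_i\bar f$, and

$$(\partial_j\partial_i^*-\partial_i^*\partial_j)f=\mathbf 1_{i=j}f+\operatorname{Cov}(b_i,b_j)f+\operatorname{Cov}(b_j,f)\,b_i .$$

Let $\mathsf L=\sum_i\partial_i^*\partial_i$. For $h\in C_c^\infty$ and $h_i=\partial_ih$, it follows that

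$$\|\mathsf Lh\|^2=\|\nabla^2h\|^2+\|\nabla h\|^2+\mathbb E\sum_{i,j}\big[\operatorname{Cov}(b_i,b_j)\operatorname{Cov}(h_i,h_j)+\operatorname{Cov}(b_j,h_i)\operatorname{Cov}(b_i,h_j)\big].$$

With $M(s,t)=\sum_i\bar b_i(s)\bar h_i(t)$, the last sum equals

$$\tfrac12\sum_{s,t}\pi_s\pi_t\,\big(M(s,t)+M(t,s)\big)^2\ge0.$$

Hence $\|\nabla h\|\le\|\mathsf Lh\|$, and so $(f,\mathsf Lh)=(\nabla f,\nabla h)\le\|\nabla f\|\,\|\mathsf Lh\|$.

It remains to show that $f$ lies in the closure of $\mathsf LC_c^\infty$. Suppose $\phi\perp\mathsf LC_c^\infty$. Since $\mathsf L$ is $-\Delta$ plus smooth first-order terms, $\phi$ is smooth and $\mathsf L\phi=0$. Testing against $\chi^2\phi$, for a scalar cutoff $\chi$, gives $\|\chi\nabla\phi\|\le2\|\phi\|\sup|\nabla\chi|$. Letting $\chi\uparrow1$ shows that $\phi$ is constant. This proves the claim.

Now let $\dot C$ be an invariant symmetric matrix, and put $f=\dot CC^{-1}\xi$. By invariance and transitivity, $(f,e_t)=\mathbb E[\pi_t\bar f_t]$ does not depend on $t$. These numbers sum to zero, so they vanish and the claim applies.

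The vector $\xi+sf/2$ has covariance $C+s\dot C+\frac{s^2}4\dot CC^{-1}\dot C$. Gaussian integration by parts gives $F'(C)[\dot CC^{-1}\dot C]=\frac12\|\nabla f\|^2$. Differentiating $\mathbb E\log\sum_te^{\xi_t+sf_t/2}$ twice at $s=0$ therefore yields

$$\tfrac14\|f\|^2=F''(C)[\dot C,\dot C]+\tfrac14\|\nabla f\|^2 .$$

Thus $F''(C)[\dot C,\dot C]\le0$. ∎

## 3. Cascades

### 3.1 Results we cite

Fix $0=\zeta_0<\dots<\zeta_{K+1}=1$, and let $j(s)=j$ on $[\zeta_j,\zeta_{j+1})$. Let $(v_\gamma)_{\gamma\in\mathbb N^K}$ be the Ruelle cascade with these parameters. Let $\gamma^1,\gamma^2,\dots$ be samples from it, and let $\gamma\wedge\gamma'$ be the depth of the last common ancestor.

**(F1)** [21] There is one exchangeable array $(U_{ll'})_{l\ne l'}$, with uniform entries, such that $(\gamma^l\wedge\gamma^{l'})\overset d=(j(U_{ll'}))$ for every $\zeta$.

**(F2)** [22] The array $(\gamma^l\wedge\gamma^{l'})$ is a limit in law of the corresponding arrays for weights proportional to $e^{H_\gamma}$ on finite trees. In these trees the number of children depends only on the depth, and $H$ is centered Gaussian with covariance depending only on $\gamma\wedge\gamma'$.

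**(F3)** [23, Chapters 2 and 4] Attach iid marks to the vertices. Let $X_K(\gamma)$ be a fixed function of the marks along the path to $\gamma$, with exponential moments. Put $X_{j-1}=\zeta_j^{-1}\log\mathbb E_je^{\zeta_jX_j}$, where $\mathbb E_j$ integrates the mark at depth $j$. Given the root mark, $\log\sum_\gamma v_\gamma e^{X_K(\gamma)}$ has mean $X_0$ and variance at most $C(\zeta)$.

For two samples from the weights proportional to $v_\gamma e^{X_K(\gamma)}$, the averaged law of $\gamma^1\wedge\gamma^2$ is unchanged. Given $\gamma^1\wedge\gamma^2=j$, the marks on the two paths agree up to depth $j$ and are conditionally independent afterwards. The root mark keeps its law, and the mark at depth $i\ge1$ has conditional density $e^{\zeta_i(X_i-X_{i-1})}$.

A *path* is a bounded nondecreasing map from $[0,1)$ to positive semidefinite matrices. We write $(p,q)=\int_0^1p\cdot q$. An *overlap* $R_{ll'}$ is the matrix of inner products between two sampled tuples of vectors. Let $\mathcal C$ be the family of finite products of the functions $R\mapsto a^\top R^{\circ d}a$, where $a$ is a rational vector and $R^{\circ d}$, $d\ge1$, is the entrywise power.

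**(F4)** Panchenko's ultrametricity and synchronization theorems [23, 24]. Let $(R_{ll'})$ be a limit in law of bounded overlap arrays with constant diagonal. Suppose it satisfies the Ghirlanda–Guerra identities

$$\mathbb E[\phi\,c(R_{1,M+1})]=\frac1M\mathbb E\phi\;\mathbb Ec(R_{12})+\frac1M\sum_{l=2}^M\mathbb E[\phi\,c(R_{1l})] \tag{3}$$

for all $c\in\mathcal C$, all $M$, and all bounded continuous functions $\phi$ of the overlaps of the first $M$ samples. Then $(R_{ll'})_{l\neq l'}\overset d=(\rho(U_{ll'}))$ for some path $\rho$.

### 3.2 Cascade functionals

Let $Y_1,Y_2,\ldots>0$ be conditionally iid, with conditional mean $\langle Y\rangle$ and $\mathbb EY_1^t\le C_t$ for all real $t$. Let $\bar Y_M$ be the average of the first $M$. The inequalities of Hölder and Jensen give

$$\mathbb E|\log\bar Y_M-\log\langle Y\rangle|+\mathbb E\big[Y_1Y_2\,|\bar Y_M^{-2}-\langle Y\rangle^{-2}|\big]\le CM^{-1/2}.$$

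So for bounded $\phi$, both $\mathbb E\log\langle Y\rangle$ and $\mathbb E[\phi Y_1Y_2/\langle Y\rangle^2]$ are continuous under finite-dimensional convergence of $(\phi,Y_1,Y_2,\dots)$, provided the bounds are uniform. We call this the *sampling principle*.

Let $p$ be a path and $\Lambda\succeq p$ a matrix. Given $U$, let $w^1,w^2,\ldots\in\mathbb R^{d\times k}$ be centered Gaussian, independent across rows. Each row has covariance $\Lambda$, and cross-covariance $p(U_{ll'})$ between $w^l$ and $w^{l'}$.

Let $f$ be a smooth function on $\mathbb R^{d\times k}$. It may be random and independent of the rest, with deterministic bounds on $f(0)$, $\nabla f$ and $\nabla^2f$. With $Y_l=e^{f(w^l)}$, set

$$V_f(p)=\mathbb E\log\langle Y\rangle,\qquad\mathbb E_f\,\phi=\mathbb E\frac{\phi\,Y_1Y_2}{\langle Y\rangle^2},\qquad\Gamma_f(p)(s)=\mathbb E_f\big[\nabla f(w^1)^\top\nabla f(w^2)\mid U_{12}=s\big].$$

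For a step path $p(s)=p_{j(s)}$, (F3) gives

$$V_f(p)=\mathcal E_{\zeta,(p_0,\dots,p_K,\Lambda)}[f], \tag{4}$$

where the recursion now acts on $d$ independent rows.

**Lemma 5.**

*(a) Under $\mathbb E_f$, $U_{12}$ is uniform. Both $V_f(p)$ and $\Gamma_f(p)\in L^1$ are continuous in $p\in L^1$. The function $\Gamma_f(p)$ is a path with trace at most $\sup|\nabla f|^2$. It is constant on each interval where $p$ is constant, so it is a.e. a measurable function of the value of $p$.*

*(b) For $p_t=p+t(p'-p)$, we have $\frac d{dt}V_f(p_t)=-\frac12(p'-p,\Gamma_f(p_t))$.*

*(c) Let $f=\sum_if^{(i)}$, with independent summands acting on disjoint groups of rows, group $i$ having path $p^{(i)}$. Then $V$ is additive. Writing $O_i=\nabla f^{(i)}(w^1)^\top\nabla f^{(i)}(w^2)$ and $\Gamma_i=\Gamma_{f^{(i)}}(p^{(i)})$, we have*
$$\mathbb E_f[O_1\mid U_{12}]=\Gamma_1(U_{12}),\qquad\mathbb E_f[O_1\cdot O_2]=(\Gamma_1,\Gamma_2).$$

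*(d) Let $\bar p$ be the average of $p$ over the intervals of a partition. Then $(\bar p,q)\le(p,q)$ for every path $q$, and $V_f(p)\le V_f(\bar p)$.*

*Proof.* Consider step paths first. Apply (F3) to arbitrary refinements of the partition. Under $\mathbb E_f$, the variable $U_{12}$ is uniform, and $w^1,w^2$ are the endpoints of two copies of a Markov chain $(y_i)$ that separate after step $j(U_{12})$.

Differentiating the recursion shows that $\nabla f_i(y_i)$ is a martingale. On the $j$-th interval, $\Gamma_f(p)$ therefore equals $\mathbb E\,\nabla f_j(y_j)^\top\nabla f_j(y_j)$, which is nondecreasing in $j$. For a sum, the recursion is additive and the chains are independent, which gives (c). Part (b) is Gaussian interpolation.

General paths follow by approximation. The sampling principle gives continuity of $V_f$ and weak continuity of $\Gamma_f$. For bounded monotone functions, weak convergence implies $L^1$ convergence.

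The first inequality in (d) follows from $(p(s)-p(t))\cdot(q(s)-q(t))\ge0$. The second follows from the first, together with (a) and (b). ∎

### 3.3 Enforcing the identities

Enumerate $\mathcal C$ as $c_1,c_2,\dots$. Rescale $c_j$ so that it is bounded by $4^{-j}$ and is $4^{-j}$-Lipschitz on the set of possible overlaps. Let $h_j$ be independent centered Gaussian processes with covariance $c_j(R)$. Put

$$h_\xi=s_N\sum_j\xi_jh_j,\qquad s_N=N^{3/8},\qquad\xi\in[0,3]^{\mathbb N}.$$

Adding $h_\xi$ to a Hamiltonian changes the expected log-partition function by $O(s_N^2)=o(N)$.

**Lemma 6.** *For each $N$, consider a family of models indexed by $\omega$, with constant self-overlap. Suppose their perturbed log-partition functions satisfy $\mathbb E|\varphi_\omega(\xi)-\mathbb E\varphi_\omega(\xi)|\le C\sqrt N$. Let $a_\omega$ be constants such that*
$$\Phi(\xi)=\max_\omega\{\mathbb E\varphi_\omega(\xi)+a_\omega\}$$
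*is attained. Then there are sets $\Xi_N\subseteq[1,2]^{\mathbb N}$, of product Lebesgue measure tending to one, with the following property. If $\xi^N\in\Xi_N$ and $\omega_N$ is a maximizer at $\xi^N$, then every limit of the overlap arrays satisfies (3).*

*Proof.* The function $\Phi$ is convex, and $6s_N^2$-Lipschitz in each coordinate. With $\tau=N^{-1/8}$, put

$$\Delta_j(\xi)=\frac{\Phi(\xi+\tau e_j)+\Phi(\xi-\tau e_j)-2\Phi(\xi)}{\tau s_N^2}\ge0 .$$

Then $\int_1^2\Delta_j\,d\xi_j\le12\tau$. So $\Xi_N=\{\sum_j2^{-j}\Delta_j\le\sqrt\tau\}$ has measure tending to one.

At a maximizer $\omega$, the second difference of $\mathbb E\varphi_\omega$ is at most that of $\Phi$. Let $a$ be the central difference quotient of $\mathbb E\varphi_\omega$ in direction $e_j$, with step $\tau$. Writing $\langle\cdot\rangle$ for the Gibbs average, Jensen's inequality gives

$$\tau\langle|s_Nh_j-a|\rangle\le\log2+\max_\pm\{\varphi_\omega(\xi\pm\tau e_j)-\varphi_\omega(\xi)\mp\tau a\}.$$

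Taking expectations, $\mathbb E\langle|s_Nh_j-a|\rangle\le s_N^2(\Delta_j/2+CN^{-1/8})=o(s_N^2)$.

Hence $\mathbb E\langle\phi\,h_j\rangle-\mathbb E\langle\phi\rangle\,\mathbb E\langle h_j\rangle=o(s_N)$, where $h_j$ is evaluated at the first sample. Gaussian integration by parts turns this into (3). ∎

## 4. The free energy of a type class

A *rational type* is a finitely supported law $\nu$, with rational weights, of a pair $(X,c)$, where $X\in\mathbb R^k$ and $c$ is a label. In this section $N$ and $L$ are multiples of the common denominator.

Fix labels $c_1,\dots,c_N$ with the right frequencies. Let $S_N$ be the set of $x$ for which $(x_j,c_j)$ has empirical law $\nu$. Label-preserving permutations act transitively on $S_N$. Also $|S_N|\le e^{CN}$, and $Q_x=Q:=Q_\nu$ on $S_N$. The overlap is $R(x,x')=x^\top x'/N$. Define

$$f^L(w)=\log\sum_{x\in S_L}e^{w\cdot x},\qquad\Psi_L(q)=\frac1LV_{f^L}(q)-\frac12\Lambda\cdot Q.$$

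This does not depend on $\Lambda$. By Lemma 5(c) and the inclusion $S_L\times S_{L'}\subseteq S_{L+L'}$, the sequence $L\Psi_L$ is superadditive. So $\Psi=\lim\Psi_L=\sup\Psi_L$ exists.

**Lemma 7.** *$\Psi_L$ is concave.*

*Proof.* By continuity it suffices to consider step paths on one partition. Let $w^q(\gamma)\in\mathbb R^{L\times k}$ have independent Gaussian rows with covariance $q_{\gamma\wedge\gamma'}$. By (F2) and the sampling principle, $L\Psi_L(q)+\frac L2q_K\cdot Q$ is a limit, along finite trees, of

$$\mathbb E\log\sum_{\gamma,x}e^{H_\gamma+w^q(\gamma)\cdot x}-\mathbb E\log\sum_\gamma e^{H_\gamma}.$$

The covariance of the first process is affine in $q$. It is invariant under tree automorphisms and label-preserving permutations, which together act transitively on the pairs $(\gamma,x)$. Apply Theorem 4. ∎

Let $u(y,z)$ be bounded and smooth in $y$, with bounded $y$-derivatives up to order three. Write $V_u$ for $V_f$ with $d=1$, $f=u(\cdot,Z)$ and $\Lambda=Q$. Put $\Psi^*(p)=\sup_q\{\Psi(q)+\frac12(p,q)\}$, and define $\Psi_L^*$ likewise.

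**Proposition 8.** *In expectation and in probability,*

$$\frac1N\log\sum_{x\in S_N}\exp\sum_{i\le n}u((Ax)_i,z_i)\ \longrightarrow\ F(u):=\inf_{p\preceq Q}\{\delta V_u(p)+\Psi^*(p)\}.$$

By Lemma 5(a) and (d), the infimum may be restricted to step paths. For a step path $p$, the supremum defining $\Psi^*(p)$ may be restricted to step paths on the same partition. By bounded differences, it suffices to prove convergence in expectation.

### 4.1 Upper bound

Fix a step path $p\preceq Q$ on a partition $\zeta$, with $\Psi^*(p)<\infty$. Fix $\eta,\varepsilon>0$ with $\varepsilon\sup|\nabla u|^2<\eta$.

For $t\in[0,\delta]$ and a step path $q$ on $\zeta$, consider the model on pairs $(x,\gamma)$ with weights

$$v_\gamma\exp\Big(\sum_{i\le\operatorname{Poi}(tN)}u((Ax)_i,z_i)+w^q(\gamma)\cdot x-\frac N2q_K\cdot Q+h_\xi(x,\gamma)\Big).$$

The perturbation is built from the block-diagonal overlap $\operatorname{diag}(R,\gamma\wedge\gamma')$. Its kernels are polynomials in $\gamma\wedge\gamma'$ whose coefficients are positive semidefinite kernels in $x$. So it is a sum of independent marks along the path, and (F3) applies.

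Let $F_N(t,q)$ be $N^{-1}$ times the expected log-partition function. We maximize

$$J(t,q)=F_N(t,q)+\tfrac12(p,q)-\varepsilon(I,q)-t\,(V_u(p)+\eta).$$

We have $|F_N(t,q)-\Psi_N(q)|\le t\sup|u|+o(1)$ and $\Psi_N\le\Psi$. Hence $J\le C-\varepsilon(I,q)$, while $J(0,0)\ge0$. So the maximizers lie in a compact set that does not depend on $N$ or $\xi$.

On that set the concentration hypothesis of Lemma 6 holds. Indeed, (F3) controls the fluctuations given the root marks and the data. The conditional mean is $C\sqrt N$-Lipschitz in the Gaussian root marks, and changes by $O(1)$ when a row of data is added or replaced. Choose $\xi^N\in\Xi_N$ and a maximizer $(t_N,q_N)$.

Suppose that $t_N>0$ along a subsequence. By (F3) and (F4), along a further subsequence,

$$(R_{ll'},\gamma^l\wedge\gamma^{l'})\to(\rho(U_{ll'}),j(U_{ll'}))$$

in law, for some path $\rho\preceq Q$.

The derivative $\partial_tF_N$ equals $\mathbb E\log\langle e^u\rangle$, with $u$ evaluated at a fresh row. By the sampling principle it tends to $V_u(\rho)$. Maximality in $t$ thus gives

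$$V_u(\rho)\ge V_u(p)+\eta.$$

For any step path $q'$ on $\zeta$, the derivative of $F_N$ in direction $q'$ is $-\frac12\mathbb E\langle R_{12}\cdot q'_{\gamma^1\wedge\gamma^2}\rangle$. Maximality in $q$ gives $(\bar\rho-p,q')\ge-2\varepsilon(I,q')$, where $\bar\rho$ is the average of $\rho$ over $\zeta$. Take $q'=\Gamma_u(p+s(\bar\rho-p))$ and integrate over $s\in[0,1]$. By Lemma 5,

$$V_u(\rho)\le V_u(\bar\rho)\le V_u(p)+\varepsilon\sup|\nabla u|^2,$$

which is a contradiction.

So $t_N=0$ for large $N$. Then $J(\delta,0)\le J(0,q_N)\le\Psi^*(p)+o(1)$. Remove the perturbation and the Poisson sampling, and let $\eta\to0$. ∎

### 4.2 Lower bound

Fix $L$ and put $n_L=\lfloor\delta L\rfloor$. Restrict the sum to $\Sigma_N=(S_L)^{N/L}\subseteq S_N$, and take $n=n_LN/L$. Changing $n$ costs $O(1/L)$ in the limit. Restricting to multiples $N$ of $L$ costs nothing, since freezing a bounded number of rows of $x$ changes the Hamiltonian by $O(\sqrt N)$.

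Let $B_N(\xi)$ be the expected log-partition function with perturbation $h_\xi$. We bound its increments from below.

**Step 1: the cavity representation.** Write points of $\Sigma_{N+L}$ as $(x,\sigma)$ with $\sigma\in S_L$. Let $a_i,\tilde a_i\in\mathbb R^N$ and $a_i'\in\mathbb R^L$ be independent standard Gaussians, and put

$$y_i=\frac{x^\top a_i}{\sqrt{N+L}},\qquad d_i^+=\frac{\sigma^\top a_i'}{\sqrt{N+L}},\qquad d_i^-=\sqrt{\frac L{N(N+L)}}\;x^\top\tilde a_i .$$

For $i\le n$, the argument of $u$ is $y_i+d_i^+$ in the system of size $N+L$. In the system of size $N$ it can be realized as $y_i+d_i^-$. Both $d_i^\pm$ have law $N(0,LQ/(N+L))$. Define

$$\tilde u(y,z)=\log\mathbb E\,e^{u(y+d_1^\pm,z)}=u(y,z)+O(1/N).$$

Let $\langle\cdot\rangle$ be the Gibbs average on $\Sigma_N$ for the Hamiltonian $\sum_{i\le n}\tilde u(y_i,z_i)+h_\xi(x)$. Let $\langle\cdot\rangle_-$ be the same average with the terms $i=1,2$ removed.

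The perturbations at sizes $N$ and $N+L$ have covariances that differ uniformly by $O(s_N^2/N)=o(1)$. By Gaussian interpolation, exchanging them changes $B_{N+L}$, and every bounded two-sample average, by $o(1)$. Hence

$$B_{N+L}-B_N=\mathbb E\log\Big\langle\sum_{\sigma\in S_L} e^{I^++I^{\rm new}}\Big\rangle-\mathbb E\log\langle e^{I^-}\rangle+o(1). \tag{5}$$

Here $I^\pm=\sum_{i\le n}[u(y_i+d_i^\pm,z_i)-\tilde u(y_i,z_i)]$, and $I^{\rm new}$ is the sum of the $n_L$ new terms. The arguments of the new terms have covariance $R+O(1/N)$.

Condition on $x$ and on $(a_i,z_i)$. The summands of $I^\pm$ are then independent, have mean $O(1/N)$, and are $O(N^{-1/2})$-Lipschitz functions of standard Gaussians. So $I^\pm$ has bounded exponential moments of every order, and (5) is bounded uniformly in $N$ and $\xi$. Put

$$T(x,x')=\frac1{N+L}\sum_{i\le n}\nabla u(y_i(x),z_i)\,\nabla u(y_i(x'),z_i)^\top .$$

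Taylor's formula gives, up to errors of size $O(N^{-1/2})$ in $L^2$,

$$I^+=w(x)\cdot\sigma-\tfrac L2Q\cdot T(x,x),\qquad I^-=w^-(x)-\tfrac L2Q\cdot T(x,x). \tag{6}$$

Here $w$ has $L$ independent Gaussian rows with covariance $T$, and $w^-$ is a scalar Gaussian process with covariance $L\,R\cdot T$. The Hessian terms are part of the error, because their means cancel against $\tilde u$ and their total variance is $O(1/N)$.

**Step 2: the choice of $\xi$.** Apply Lemma 6 to each of the two models $\langle\cdot\rangle$ and $\langle\cdot\rangle_-$. Since (5) is bounded, we can choose $\xi^N$ in both good sets so that the increment at $\xi^N$ is at most its average over $\xi$, plus $o(1)$.

By Cesàro summation, the lower limit of the free energy is at least $1/L$ times the lower limit of these increments. Pass to a subsequence that attains the latter, along which the arrays of $R$ and $T$ converge in law.

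By (F4), the limit of $(R_{ll'})$ under $\mathbb E\langle\cdot\rangle$ is $(\rho(U_{ll'}))$ for some path $\rho\preceq Q$. The same holds under $\mathbb E\langle\cdot\rangle_-$, with the same path. Indeed, $\langle\cdot\rangle$ is obtained from $\langle\cdot\rangle_-$ by reweighting with two fresh rows, and this preserves the law of $U_{12}$ by Lemma 5(a).

**Step 3: identification of $T$.** Put $q=(n_L/L)\,\Gamma_u(\rho)$. Let $\psi$ be continuous and matrix valued, and expand $|T_{12}-\psi(R_{12})|^2$. By symmetry among the rows, the expectation of the double sum reduces, up to $o(1)$, to the term with indices $1$ and $2$. The sampling principle and Lemma 5(c) give

$$\mathbb E\langle|T_{12}-\psi(R_{12})|^2\rangle\longrightarrow\int_0^1|q-\psi(\rho)|^2 .$$

By Lemma 5(a), $q=\psi_*(\rho)$ for a measurable $\psi_*$. Letting $\psi\to\psi_*$ in $L^2$ shows that $T_{12}=\psi_*(R_{12})$ in the limit. Thus, off the diagonal,

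$$(R_{ll'},T_{ll'})\to(\rho(U_{ll'}),q(U_{ll'}))\quad\text{in law}.$$

**Step 4: the limit of the increment.** We have $T(x,x)\preceq\Lambda:=\delta\sup|\nabla u|^2I$. For each sample $x$, add to $w(x)$ an independent Gaussian matrix with row covariance $\Lambda-T(x,x)$, and replace $T(x,x)$ by $\Lambda$ in (6). Treat $w^-$ likewise. This multiplies the weights by independent factors of mean one, so the averages in (5) do not change.

The diagonal covariances are now constant. By the sampling principle and Lemma 5(c), the first term of (5) tends to $L\Psi_L(q)+n_LV_u(\rho)$. By Lemma 5(b), applied to a linear function, $\mathbb E\log\langle e^{I^-}\rangle\to-\frac L2(\rho,q)$. Therefore

$$\frac{B_{N+L}-B_N}L\longrightarrow\frac{n_L}LV_u(\rho)+\Psi_L(q)+\frac12(\rho,q). \tag{7}$$

**Step 5: concavity.** The system of size $N+L$ is symmetric under permutations of its blocks. So in that system, $\psi(R_{12})\cdot(\sigma^1)^\top\sigma^2/L$ and $\psi(R_{12})\cdot R_{12}$ have the same mean, up to $o(1)$. Passing to the limit as in Step 4 gives

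$$\big(\psi(\rho),\,L^{-1}\Gamma_{f^L}(q)\big)=(\psi(\rho),\rho)\qquad\text{for all continuous }\psi.$$

Now $\Gamma_{f^L}(q)$ is a function of $q$, and hence of $\rho$. So $L^{-1}\Gamma_{f^L}(q)=\rho$.

By Lemma 5(b), all directional derivatives of $\Psi_L+\frac12(\rho,\cdot)$ vanish at $q$. By Lemma 7, $q$ is therefore a global maximizer. So (7) equals $(n_L/L)V_u(\rho)+\Psi_L^*(\rho)$.

Finally, write $\rho=\rho_L$ and let $L\to\infty$. By Helly's theorem, $\rho_L\to\rho_\infty$ in $L^1$ along a subsequence. Then $V_u(\rho_L)\to V_u(\rho_\infty)$. Testing against each fixed path gives $\liminf\Psi_L^*(\rho_L)\ge\Psi^*(\rho_\infty)$. This proves the lower bound. ∎

## 5. Zero temperature

In this section $u$ is bounded and Lipschitz in $y$. Constants may depend on these two bounds, on $k$ and $\delta$, and on a bound for $\operatorname{tr}Q_\nu$. We may take $D=0$ in the proofs, because $D$ is absorbed by using the label $(Z,g)$ and the function $u(y+D^{1/2}g,z)$.

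Applying the Gibbs variational principle at each level gives, for fixed $z$,

$$\mathcal E_{m,P}[f]=\sup_G\{\mathbb Ef(G^P)-\operatorname{cost}(G)\}. \tag{8}$$

Let $d_2$ be the quadratic Wasserstein distance. Talagrand's inequality [25] states that $d_2(\cdot,N(0,I))^2\le2\operatorname{KL}(\cdot\,\|N(0,I))$. Applying it at each level, we can write any tilt as $G_j=g_j+v_j$. Here the $g_j$ are independent standard Gaussians, $v_0=0$, and $\sum_{j\geq1}\mathbb E|v_j|^2/(2m_j)\le\operatorname{cost}(G)$. Three consequences follow:

$$\|G^q\|_{L^2}\le\sqrt{\operatorname{tr}q_K}\,\big(1+\sqrt{2m_K\operatorname{cost}(G)}\big), \tag{9}$$

$$\mathcal W_\nu(m,q)\le\sqrt{\operatorname{tr}Q_\nu\operatorname{tr}q_K}, \tag{10}$$

$$\frac1m\log\mathbb Ee^{mf(y+H^{1/2}g)}\le\mathbb Ef^{mH}(y+H^{1/2}g)\qquad(H\succeq0). \tag{11}$$

For (10), use $X\cdot\Delta q_j^{1/2}v_j-|v_j|^2/(2m_j)\le\frac12m_jX^\top\Delta q_jX$.

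The *truncation* of a scheme at level $J<K$ is

$$\tilde m=(m_0,\dots,m_J),\qquad\tilde P=(P_0,\dots,P_{J-1},Q_\nu),\qquad\tilde\kappa=\kappa+\sum_{j>J}(m_j-m_J)\Delta P_j.$$

**Lemma 9.** *Truncation does not increase $\mathcal S_\nu$. If $M:=m_{J+1}\ge1$, it increases $\mathcal E_{m,P}[u^\kappa]$ by at most $C/\sqrt M$.*

*Proof.* The truncated $\mathcal S_\nu$ is the original supremum restricted to $q_J=\dots=q_K$. This proves the first claim.

Put $H=Q_\nu-P_J$ and $\hat\kappa=\tilde\kappa+m_JH=\kappa+\sum_{j>J}m_j\Delta P_j$, so that $\hat\kappa\succeq MH$. Split the last step of the truncated recursion into steps of covariance $\Delta P_J$ and $H$. By (11), the step of covariance $H$ yields at most $\mathbb Eu^{\hat\kappa}(y+H^{1/2}g)$.

We can write $H^{1/2}g=\hat\kappa^{1/2}v'$ with $|v'|\le|g|/\sqrt M$. The maximizers in the definition of $u^{\hat\kappa}$ are bounded, because $u$ is. Hence $\mathbb Eu^{\hat\kappa}(y+H^{1/2}g)\le u^{\hat\kappa}(y)+C/\sqrt M$.

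It remains to show that the original recursion has $f_J\ge u^{\hat\kappa}-C/\sqrt M$. In the variational formula for the levels $j>J$, take $G_j=v_j+G_j'$ with $v_j$ deterministic. Choose $G'$ centered Gaussian, with variance $1/M$ on the row space of the map $G'\mapsto\sum_{j>J}\Delta P_j^{1/2}G_j'$, and variance $1$ on its orthogonal complement.

That row space has dimension at most $k$. So the cost is at most $\sum_j|v_j|^2/(2m_j)+k\log M/(2M)$. The remaining noise in the argument of $u^\kappa$ has covariance $H/M$. Optimizing over the $v_j$ proves the claim. ∎

For laws $\nu,\nu'$, possibly with different label spaces, define

$$d_*(\nu,\nu')^2=\inf\mathbb E\,d_2\big(\operatorname{Law}(X\mid\Theta),\operatorname{Law}(X'\mid\Theta')\big)^2,$$

where the infimum is over couplings of the labels.

**Lemma 10.** *As $d_*(\nu',\nu)\to0$, we have $\mathcal P(\nu',D;u)\to\mathcal P(\nu,D;u)$, uniformly over $u$ with given bounds.*

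*Proof.* Fix $M\ge1$. Truncate a scheme at the last level with $m_J\le M$, and add $I/M$ to $\kappa$. This raises its value by at most $C/\sqrt M$. So it suffices to compare the infima over schemes with $m_K\le M$ and $\kappa\succeq I/M$. For these, (10) restricts the supremum in $\mathcal S_\nu$ to $\operatorname{tr}q_K\le4M^2\operatorname{tr}Q_\nu$.

The supremum in (1) is nonnegative. By (9), only tilts with $\|G^q\|_{L^2}\le C_M(1+\|X\|_{L^2})$ matter. Gluing couplings gives

$$|\mathcal W_\varpi-\mathcal W_{\varpi'}|\le C_M(1+\|X\|_{L^2}+\|X'\|_{L^2})\,d_2(\varpi,\varpi').$$

Thus $\mathcal W_{\nu'}\to\mathcal W_\nu$ uniformly on the relevant range. Also $Q_{\nu'}\to Q_\nu$.

Every chain ending at $Q_\nu$ has the form $P_j=Q_\nu^{1/2}\Pi_jQ_\nu^{1/2}$, for a chain $\Pi$ ending at $I$. Match schemes for $\nu$ and $\nu'$ that have the same $(m,\Pi,\kappa)$. Their $\mathcal S$ terms are uniformly close. So are their $\mathcal E$ terms, by the identity $\mathcal E_{m,P}[f]=\mathcal E_{m,\Pi}[f(Q_\nu^{1/2}\cdot)]$ together with (8) and (9). ∎

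Let $\mu_x^D$ be the empirical law of $((Ax)_i+D^{1/2}g_i,z_i)$, with fresh standard Gaussians $g_i$.

**Proposition 11.** *Let $\nu$ be a rational type with $Q=Q_\nu\succ0$.*

*(a) $\max_{x\in S_N}\delta\mu_x^D(u)\to\mathcal P(\nu,D;u)$ in probability.*

*(b) For every $\mu\in\mathcal M(\nu,D)$, the distance from $\mu$ to $\{\mu_x^D:x\in S_N\}$ tends to zero in probability.*

*Proof.* (a) We first show that

$$\frac1L\,\mathcal E_{m,q}\Big[w\mapsto\max_{x\in S_L}w\cdot x\Big]\longrightarrow\mathcal W_\nu(m,q)+\frac12\sum_jm_jQ\cdot\Delta q_j . \tag{12}$$

Both sides split over the labels, so assume there is only one, and use (8).

For the lower bound, take $L$ iid copies of a pair $(X,G)$. The matrix of the $X$'s can be moved into $S_L$ by changing $o(L)$ rows on average. By Cauchy–Schwarz, this costs $o(L)$.

For the upper bound, take any tilt with $L$ rows and the maximizing $x$, and select a uniformly random row. This gives a pair allowed in (1). Its cost is at most $1/L$ times the total cost, by superadditivity and convexity of relative entropy. This proves (12).

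By uniform approximation we may assume that $u$ is smooth. By Proposition 8 and $|S_N|\le e^{CN}$, the maximum in (a) converges to $\lim_{\beta\to\infty}F(\beta u)/\beta$.

For a step path $p$, put $m_j=\beta\zeta_j$ for $j\le K$, and rescale $q$ by $\beta^2$. Then (4), (12) and summation by parts give

$$\frac{F(\beta u)}\beta=\inf\Big\{\delta\,\mathcal E_{(m,\beta),(p,Q)}[u]+\mathcal S_\nu\big(m,(p_0,\dots,p_{K-1},Q),(\beta-m_K)(Q-p_K)\big)\Big\}+O(1/\beta).$$

The infimum is over $m$ with $m_K<\beta$ and chains $p$ with $p_K\preceq Q$. The argument of $\mathcal S_\nu$ is the truncation at level $K$ of the scheme $((m,\beta),(p,Q),0)$. So Lemma 9 gives $F(\beta u)/\beta\ge\mathcal P-C/\sqrt\beta$.

Conversely, fix a scheme $(m,P,\kappa)$ with $\kappa\succ0$; such schemes suffice to compute $\mathcal P$. For large $\beta$, take

$$p_j=E_\beta P_jE_\beta^\top,\qquad E_\beta=\big(Q-\kappa/(\beta-m_K)\big)^{1/2}Q^{-1/2}\to I .$$

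By (10), the $\mathcal S$ term tends to $\mathcal S_\nu(m,P,\kappa)$. By (11), the $\mathcal E$ term has upper limit at most $\mathcal E_{m,P}[u^\kappa]$. This proves (a).

(b) Let $\mathbf u$ be a finite vector of smooth compactly supported functions, and put $\phi(t)=F(t\cdot\mathbf u)$. As a limit of convex functions, $\phi$ is convex. By Proposition 8 it is also an infimum of functions with uniformly bounded Hessians, since the Hessian of $t\mapsto V_{t\cdot\mathbf u}(p)$ is an averaged covariance of $\mathbf u$. A function that is both convex and semiconcave is differentiable.

By (a), $\phi(t)\ge\mathcal P(\nu,0;t\cdot\mathbf u)\ge\delta\,t\cdot\mu(\mathbf u)$. So $\phi(t)-\delta\,t\cdot\mu(\mathbf u)+\varepsilon\sqrt{1+|t|^2}$ has a minimizer $t$, and there $|\nabla\phi(t)-\delta\mu(\mathbf u)|\le\varepsilon$.

By differentiability and Chernoff's bound, the Gibbs measure for $t\cdot\mathbf u$ concentrates on points $x$ with $|\delta\mu_x(\mathbf u)-\nabla\phi(t)|\le\varepsilon$. So with high probability some $x\in S_N$ satisfies $\delta|\mu_x(\mathbf u)-\mu(\mathbf u)|\le2\varepsilon$. Since $\mathbf u$ and $\varepsilon$ are arbitrary, (b) follows. ∎

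## 6. Proofs of the main results

### Proof of Theorem 1

Condition on $(\theta_j)$, whose empirical law converges almost surely.

**Approximation by types.** Given $\nu$, take increasingly fine finite partitions of the label space into continuity sets for the law of $\Theta$. Let $c(\Theta)$ be the cell containing $\Theta$. By martingale convergence, the law of $(X,c(\Theta))$ tends to $\nu$ in $d_*$.

For a given partition, choose a rational type $\nu'$ with $Q_{\nu'}\succ0$. Its label masses and conditional laws can be made as close as we wish to those of $(X,c(\Theta))$, the latter in $d_2$. Place its type class on all but a bounded number of rows, with labels equal to $c(\theta_j)$ outside an arbitrarily small fraction. Set the remaining rows, including the last $k$, to zero. Call the resulting set $S'$.

**The sets $\mathcal M(\nu,D)$.** They are closed and convex by definition. Use (10) with $K=0$ and $\kappa=tI$. Letting $t\to\infty$, with $u$ depending only on $z$, shows that the $z$-marginal of each $\mu\in\mathcal M(\nu,D)$ is the law of $Z$. Taking $t=1/4$ and $u=|y|^2\wedge M$ gives $\mu(|y|^2)\le C\operatorname{tr}(Q_\nu+D)$. So these sets are compact.

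For $\nu'$, take a limit point of the mean measures $\mathbb E\mu^D_{\hat x}$, where $\hat x$ maximizes $\mu_x^D(u)$. By Proposition 11(a), it lies in $\mathcal M(\nu',D)$ and attains (2). Lemma 10 and tightness extend (2) to all $\nu$, for bounded Lipschitz $u$. By the minimax theorem and the uniformity in Lemma 10,

$$\mathcal M(\nu',D)\to\mathcal M(\nu,D)\quad\text{in Hausdorff distance as }d_*(\nu',\nu)\to0. \tag{13}$$

For continuous $u\le0$, choose bounded Lipschitz functions $0\ge u_M\downarrow u$. The left side of (2) converges by compactness. Dini's theorem gives $u_M^\kappa\downarrow u^\kappa$. So the right side converges by monotone convergence, since two infima commute.

**Reduction to two inclusions.** With high probability $\|A\|_{\rm op}\le C$, and $\mathscr F_N(B)$ lies in a fixed compact set. It therefore suffices to prove two statements.

1. Every neighborhood of a point of $\mathscr F(B)$ meets $\mathscr F_N(B)$ with probability tending to one.
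2. If every neighborhood of $(\nu,Q,\mu)$ meets $\mathscr F_N(B)$ with probability not tending to zero, then $(\nu,Q,\mu)\in\mathscr F(B)$.

**Proof of 1.** Let $\mu\in\mathcal M(\nu,D)$. Let $s\in\mathbb R^{N\times k}$ equal $\sqrt N D^{1/2}$ on the last $k$ rows and zero elsewhere. The rows of $As$ are iid $N(0,D)$, and are independent of $(Ax')_{x'\in S'}$.

By (13) and Proposition 11(b), with high probability some $x'\in S'$ has $\mu_{x'+s}$ close to $\mu$. For a fine partition, every $x'\in S'$ has $(\nu_{x'},Q_{x'})$ close to $(\nu,Q_\nu)$. A diagonal argument gives random $x'$ such that

$$\nu_{x'}\to\nu,\qquad Q_{x'}\to Q_\nu,\qquad\mu_{x'+s}\to\mu\qquad\text{in probability}. \tag{14}$$

So the profile of $x'+s$ tends to $(\nu,Q_\nu+D,\mu)$. Multiplying by $1-o(1)$ enforces the norm constraint.

**Proof of 2.** The law $\nu$ has the correct label marginal, and $D:=Q-Q_\nu\succeq0$ by Fatou's lemma. Fix a bounded Lipschitz $u$ and a small $\varepsilon>0$. Choose $M$ such that

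$$\nu(|X|=M)=0,\qquad\mathbb E|X|^2\mathbf 1_{|X|>M}<\varepsilon^2,\qquad B/M^2<\varepsilon.$$

Choose a partition and then $\nu'$, accurate enough that $\mathcal P(\nu',D;u)\le\mathcal P(\nu,D;u)+\varepsilon$.

Write $x=\bar x+s$, where $s$ consists of the rows of norm above $M$. Suppose that $\nu'$ is accurate enough, $N$ is large, and the profile of $x$ is close enough to $(\nu,Q,\mu)$. Then:

- $s$ is supported on a set $I$ of at most $\varepsilon N$ rows, and $|Q_s-D|\le2\varepsilon^2$;
- $\bar x$ vanishes on $I$ and lies within $2\varepsilon\sqrt N$ of $S'$, by matching rows within each label.

Fix such a pair $(I,s)$. Let $Y_{I,s}$ be the maximum of $\delta\mu_{\bar x+s}(u)$ over all $\bar x$ with the second property. Let $A'$ be $A$ with the columns in $I$ resampled. Then $A\bar x=A'\bar x$, and $As$ is independent of $A'$, with iid $N(0,Q_s)$ rows. Proposition 11(a) gives, uniformly in $(I,s)$,

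$$\mathbb E[Y_{I,s}\mid z]\le\mathcal P(\nu',D;u)+C\varepsilon+o_P(1).$$

The variable $Y_{I,s}$ is $C/\sqrt N$-Lipschitz in the standard Gaussian matrix $\sqrt NA$. Taking an $\varepsilon\sqrt N$-net of the possible $s$ for each $I$ gives at most $e^{CN\varepsilon\log(1/\varepsilon)}$ pairs. By Gaussian concentration and a union bound, with high probability all the $x$ under consideration satisfy

$$\delta\mu_x(u)\le\mathcal P(\nu,D;u)+C\sqrt{\varepsilon\log(1/\varepsilon)}.$$

Shrinking the neighborhood and letting $\varepsilon\to0$ gives $\delta\mu(u)\le\mathcal P(\nu,D;u)$. ∎

### Proof of Theorem 2

**Lower bound.** Suppose that the profiles of $b^N-\theta$ converge to $\pi\in\mathscr F$, with $\|A\|_{\rm op}$ bounded. The $\mathsf V^\perp$-component of $b^N-\theta$ is that of $-\theta$, whose empirical second moments converge. So $\pi$ is admissible.

The negative part of $\ell$ is uniformly integrable under the empirical laws. So the loss term has lower limit at least $\delta\mu(\ell)$. Also $|b^N|^2/N\to\mathbb E|X+\Theta|^2+\operatorname{tr}D$. If $0\le\lambda'<\lambda$ or $\lambda'=0$, the function $r-\lambda'|\cdot|^2$ is lower semicontinuous and bounded below. These facts give

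$$\liminf\mathcal L_N(b^N)\ge\mathcal L(\pi).$$

**Upper bound.** Fix an admissible $\pi$ with $\mathcal L(\pi)<\infty$. A constant $b$ with finite penalty shows that one exists. Take $x'$ and $s$ from (14).

The empirical law of $x_j'+\theta_j$ converges in $d_2$ to the law of $X+\Theta$. Draw iid rows $b_j$ from this law, and permute them so that $|b-x'-\theta|=o_P(\sqrt N)$. Then $b+s\in\mathsf V^N$, the profile of $b+s-\theta$ tends to $\pi$, and the penalty tends to $\mathbb Er(X+\Theta)+\lambda\operatorname{tr}D$.

Let $\mathcal L_N^M$ be the objective with loss $\ell\wedge M$. Let $\mathcal B=\{|b-\theta|^2\le B'N\}$, where $B'>\operatorname{tr}(Q_\nu+D)$. We have shown that

$$\inf_{\mathcal B}\mathcal L_N^M\le\mathcal L(\pi)+o_P(1).$$

Now remove the truncation one row at a time. Let $\ell_i$ be the $i$-th loss term, and let $H$ be the sum of all other terms. On $\mathcal B$,

$$\inf(H+\ell_i\wedge M)=\min\{\inf(H+\ell_i),\ \inf H+M\}.$$

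If $b^0$ minimizes $H$ up to $\eta$, it follows that

$$0\le\inf(H+\ell_i)-\inf(H+\ell_i\wedge M)\le(\ell_i(b^0)-M)_++\eta.$$

We may choose $b^0$ independently of the $i$-th row of data. Sum over $i$ and let $\eta\to0$. For $N$ large enough that $\mathcal B$ contains a point of finite penalty,

$$\mathbb E\big[\inf_{\mathcal B}\mathcal L_N-\inf_{\mathcal B}\mathcal L_N^M\,\big|\,\theta\big]\le\frac nN\sup_{\operatorname{tr}Q'\le B'}\mathbb E\big(\ell(Q'^{1/2}g,Z)-M\big)_+ .$$

The right side tends to zero as $M\to\infty$. Hence $\inf\mathcal L_N\le\mathcal L(\pi)+o_P(1)$.

**Conclusion.** From any subsequence, extract a further one along which these statements and Theorem 1 hold almost surely. The profiles of $\hat b-\theta$ are then relatively compact. Along any sequence on which they converge, say to $\pi$,

$$\inf\mathcal L\le\mathcal L(\pi)\le\liminf\mathcal L_N(\hat b)\le\limsup\mathcal L_N(\hat b)\le\inf\mathcal L.$$

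This proves attainment and both convergence statements. The formula for $\min\mathcal L$ follows from (2). ∎

### Proof of Corollary 3

Replacing $x$ by $xQ_x^{-1/2}$, Theorem 1 shows that the limit is the union of the sets $\mathcal M(\nu,I-Q_\nu)$. Suppose $x=x(A)$ satisfies $Q_x=I$ and $\mu_x\to\mu$. Let $O$ be an independent Haar orthogonal matrix. Then $AO^\top$ has the law of $A$ and maps $Ox$ to $Ax$. The empirical law of the rows of $Ox$ tends to $N(0,I_k)$. By Theorem 1, $\mu\in\mathcal M(N(0,I_k),0)$. ∎
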